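\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathit{Ric}}
\newcommand{\Rc}{\mathring R}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Herm}{Herm}
\begin{document}
\title[Stable Ricci solitons]{Stable Ricci solitons which are not Einstein}
\author{Claude}
\date{Autonomous unpublished manuscript}
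\begin{abstract}
We construct compact simply connected shrinking Ricci solitons which are
strictly linearly stable but not Einstein. They exist in infinitely many
dimensions, and each of them is the limit of an open set of normalized Ricci
flows. Thus the conjecture of H.-D.~Cao that stable compact solitons are
Einstein is false in high dimensions.

The manifolds are quotients of intersections of hermitian quadrics. When the
dimension is large, both the existence and the stability of the soliton are
governed by an explicit cubic map of the coefficients of the quadrics.
\end{abstract}
\maketitle

A (shrinking) \emph{Ricci soliton} is a riemannian metric $g$ together with a
function $f$ such that $\Ric+\nabla df=\lambda g$ for a constant $\lambda>0$.
On a compact manifold, solitons are the critical points of Perelman's entropy
$\nu$, which increases along the Ricci flow~\cite{Per}. A soliton is
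\emph{linearly stable} if the second variation of $\nu$ is nonpositive, and
\emph{strictly} so if it is negative modulo scaling and diffeomorphisms. Only
stable solitons can be expected to model the singularities of generic flows.

The round sphere and many other symmetric spaces are stable~\cite{CH}, but these
are Einstein. The first compact solitons which are not Einstein were K\"ahler
metrics on projective bundles, found by Koiso~\cite{Koi} and Cao. Apostolov,
Calderbank, Gauduchon and T{\o}nnesen-Friedman~\cite[\S2]{ACGT} showed that an
admissible projective bundle over a product of K\"ahler--Einstein manifolds
carries a K\"ahler--Ricci soliton exactly when it is Fano. (The conjecture on
weakly Bochner-flat metrics made in that paper has been proved by
X.~Wang~\cite{Wang}; we follow its other thread.) All of these solitons are
unstable, by the theorem of Hall and Murphy~\cite{HM} on K\"ahler solitons with
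$h^{1,1}\geq2$. Buttsworth and Wood~\cite{BW} have recently found a non-K\"ahler
example in dimension $8$. To our knowledge, however, no compact non-Einstein
soliton has been shown to be stable. Cao has conjectured that there are none, at
least in dimension four (see~\cite{Cao,CZ2}).

We prove that in high dimensions there are. Our main result,
Theorem~\ref{t:main}, states that \emph{in infinitely many dimensions there is a
compact simply connected manifold with a strictly linearly stable Ricci soliton
which is not Einstein}. Consequently a non-Einstein compact singularity of the
Ricci flow can persist under all small perturbations of the initial metric. The
dimensions are very large, and the four dimensional conjecture remains open.

The starting point is the description of the fibres of an admissible bundle as
K\"ahler quotients: one intersects a vector space with hermitian quadrics and
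divides by a compact group. We keep this description, but use more quadrics than
the moment map provides. The induced metric is nearly a soliton when the
dimension is large, for the same reason that a large sphere resembles a gaussian
space. As in~\cite{ACGT}, the construction then comes down to finding a common
zero of two explicit polynomials. Stability is decided by the jacobian at this
zero, together with a similar matrix which the extra quadrics make positive.

We proceed as follows. Section~\ref{s:prelim} recalls the stability operator and
defines the manifolds. In section~\ref{s:approx} we solve the soliton equation
to all orders in the inverse of the dimension; one calculation is deferred to
Appendix~\ref{app}. In section~\ref{s:spec} we find the top of the spectrum of
the stability operator, and in section~\ref{s:exact} we pass to exact solitons.
The scheme of a high order approximation followed by an inverse with polynomial
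bounds is familiar from adiabatic limits, as in~\cite{Fine}.

\tableofcontents

\section{Solitons and quotients of hermitian quadrics}\label{s:prelim}

\subsection{The stability operator}

We write $A\circ B=\frac12(AB+BA)$ for endomorphisms. For $\eps>0$, a metric $g$
and a vector field $X$, put
\[
E(g,X)=\eps\Ric+\tfrac12L_Xg-g,
\]
so that solitons are the solutions of $E=0$ with $X=\grad f$. Given $(g,f)$, we
use the probability measure proportional to $e^{-f/\eps}\mathrm{vol}_g$, with
$L^2$ product $(\cdot,\cdot)$ and norm $\|\cdot\|$. Pointwise norms $|\cdot|$ of
tensors are Hilbert--Schmidt norms. We set
\[
\Delta_f=\eps\Delta-\nabla_{\grad f},\qquad
\dv_fh=\eps\dv h-h(\grad f,\cdot),\qquad \cL=\Delta_f+2\eps\Rc,
\]
where $\Delta=\tr\nabla^2$ and $\Rc$ is the action of the curvature on symmetric
$2$-tensors, with $\Rc g=\Ric$. On a soliton there are the standard identities
(see~\cite{CZ1,CZ2})
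\begin{equation}\label{ident}\begin{gathered}
\cL\Ric=2\Ric,\qquad \cL\nabla df=0,\qquad d(\Delta_f+2)f=0,\\
\dv_f\cL h=(\Delta_f+1)\dv_fh,\qquad (\Delta_f+1)du=d(\Delta_f+2)u.
\end{gathered}\end{equation}
For a general pair $(g,f)$, they hold up to terms which are linear in $E$,
$\nabla E$, $\nabla^2E$, and involve at most one derivative of $h$ or $u$.

By Cao and Zhu~\cite{CZ1,CZ2}, the space
\[
\mathcal V=\{h:\dv_fh=0,\ (h,\Ric)=0\}
\]
is a complement to the directions of scaling and diffeomorphism, it is preserved
by $\cL$, and the second variation of $\nu$ on it is a positive multiple of
$(\cL h,h)$. So strict linear stability means that $\cL<0$ on $\mathcal V$.

We need two formulae which hold for any $(g,f)$. First, the derivative of $E$ at
$(g,\grad f)$ in the direction $(h,Y)$ is
\begin{equation}\label{lin}
\dot E=-\tfrac12\cL h+E\circ h+\tfrac12L_{Y+\cB(h)}g,\qquad
\cB(h)=\eps(\dv h-\tfrac12d\tr h)^\sharp.
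\end{equation}
Second, $|\nabla h|^2+2\nabla_ih_{jk}\nabla_jh_{ik}\geq0$, since it is a
multiple of the squared norm of the symmetrized derivative. Integrating by parts
gives a weighted form of Koiso's estimate (cf.~\cite[Ch.~12]{Besse}):
\begin{equation}\label{koiso}
\eps\|\nabla h\|^2\geq2\|h\|^2-2\eps(\Rc h,h)+2(E\circ h,h)
-2\eps^{-1}\|\dv_fh\|^2.
\end{equation}

\subsection{The manifolds}\label{s:mfds}

Fix an integer $j\geq10$ with $j\equiv10\bmod12$. Let $U=S^j\C^3$; its dimension
$r=\frac12(j+1)(j+2)$ is even. Let $G$ be the image of $SU(3)\times U(1)$ in the
unitary group of $U$, where $U(1)$ acts by scalars. Let $W_0=\C^3$, with
$(\gamma,t)$ acting by $t^{-2}\gamma$. This is a representation of $G$ because
$j\equiv1\bmod3$.

Let $\cH=\Herm(U)$, with inner product $\langle A,B\rangle=\frac1r\tr AB$ and
orthonormal basis $A_a$. It is the sum of $j+1$ inequivalent irreducible
representations of real type. We write the Lie algebra of $G$ as $i\fg$, where
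$\fg\subset\cH$ is the sum of the trivial and adjoint summands.

Choose traceless hermitian $3\times3$ matrices $t_1,\ldots,t_8$ with
$\frac13\tr t_it_k=\delta_{ik}$. Then $t_i\circ t_k=\delta_{ik}+\sum_ld_{ikl}t_l$,
where $d$ is symmetric and tracefree and
$\sum_{i,k}d_{ikl}d_{ikm}=\frac52\delta_{lm}$. If a traceless $t$ acts on $U$ as
$T$, then
\[
\tfrac1r\tr T^2=\tfrac{j(j+3)}{12}\tr t^2,\qquad
\tfrac1r\tr T^3=\tfrac{j(j+3)(2j+3)}{60}\tr t^3.
\]
Hence $\fg$ has an orthonormal basis $\xi_\alpha$ consisting of $\xi_0=1$ and
$\xi_i=\kappa T_i$, and
\begin{equation}\label{kappa}
\langle\xi_i\circ\xi_k,\xi_l\rangle=\tau d_{ikl},\qquad\text{where}\quad
\kappa=\frac2{\sqrt{j(j+3)}},\quad\tau=\frac{2j+3}5\,\kappa.
\end{equation}

Let $W$ be $W_0$ or $W_0\oplus U$, and let $ik_\xi$ denote the action of $i\xi$
on $W$. On $W_0$ we have $k_1=-2$ and $k_{\xi_i}=\kappa t_i$. Put
\[
V=\Hom(\C^n,U)\oplus W\ni v=(x,y),\qquad \eps=1/\dim_\R V.
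\]
For $T\in\Herm(W)$ we write $T[y]=\langle Ty,y\rangle$. Given a $G$-equivariant
linear map $q\colon\cH\to\Herm(W)$, $A\mapsto q_A$, define
\begin{gather*}
Q_Av=(Ax,q_Ay),\qquad K_\xi v=(i\xi x,ik_\xi y),\\
\tilde M=\{v:\langle Q_Av,v\rangle=\langle A,1\rangle\text{ for all }A\in\cH\},
\qquad M=\tilde M/G.
\end{gather*}
We abbreviate $q_a=q_{A_a}$, $Q_a=Q_{A_a}$, $k_\alpha=k_{\xi_\alpha}$ and
$K_\alpha=K_{\xi_\alpha}$, and sum over repeated indices. The equations of
$\tilde M$ say that
\begin{equation}\label{xx}
r\,xx^*=1-q_a[y]A_a.
\end{equation}
When $W=W_0$, the map $q$ vanishes on $\fg^\perp$, and it is determined by two
real numbers:
\[
q_1=b,\qquad q_{\xi_i}=c\,t_i.
\]

\begin{lemma}\label{l:mfd}
If $W=W_0$, $b,c>0$ and $n>r$, then the quadrics meet transversally, $G$ acts
freely on $\tilde M$, and $M$ is a compact simply connected manifold of dimension
$2nr-r^2-3$.
\end{lemma}
\begin{proof}
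Compactness follows from $Q_1>0$. If $y$ is a multiple of the first basis vector
$e_1$, then $q_a[y]A_a$ acts on a monomial of degree $m$ in $e_1$ by
$|y|^2(b+c\kappa(3m-j))$. Its largest eigenvalue is therefore simple, for every
$y\neq0$. By~\eqref{xx}, $y$ ranges over a closed ball $\Omega$, and $x$ has
rank $r$ over the interior and rank $r-1$ over the boundary.

If $Q_Av=0$, then $Ax=0$, so $A$ has rank at most one. Also
$\tr A=r\langle Q_Av,v\rangle=0$, so $A=0$. This gives transversality.

An element of $G$ which fixes $v$ fixes a hyperplane in $U$ pointwise.
Diagonalize its $SU(3)$ part. If it is not scalar, we may suppose that the
eigenvalues on $e_1,e_2$ differ. Then the eigenvalues differ within each of the
disjoint pairs $\{e_1^j,e_1^{j-1}e_2\}$ and $\{e_1e_2^{j-1},e_2^j\}$, so the
fixed space has codimension at least two. Hence the element is scalar, and so
trivial.

Finally, the part of $\tilde M$ over the interior of $\Omega$ is the product of
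a ball with the simply connected Stiefel manifold $\mathit{St}=\{e:ee^*=1\}$,
where $e=(xx^*)^{-1/2}x$. Its complement has codimension at least $4$, and $G$
is connected.
\end{proof}

The same manifold has a \emph{second description}. Regarding the last column
$x_n$ of $x$ as part of $y$ replaces $(n,W_0,q)$ by
$(n-1,W_0\oplus U,q\oplus\id)$, and does not change $\eps$. The conclusions of
Lemma~\ref{l:mfd} persist for nearby equivariant maps. These are block diagonal,
since the centre of $G$ acts trivially on $\cH$ and has weights $-2$ and $1$ on
$W_0$ and $U$. In both descriptions, $y$ ranges over a compact star-shaped set
$\Omega$, and the rest of this section applies to both.

Let $g_0$ be the quotient of the induced metric, and let $f_0=\frac12|v|^2$ and
$X_0=\grad f_0$. We identify tensors on $M$ with $G$-invariant tensors on the
horizontal bundle $H\subset T\tilde M$, and let $P\colon V\to H$ be the
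orthogonal projection. The normal vectors $Q_av$ and the vertical vectors
$K_\alpha v$ have Gram matrices
\begin{align*}
\Lambda_{ab}&=\delta_{ab}+D(A_a,A_b)[y],&D(A,B)&=q_A\circ q_B-q_{A\circ B},\\
\Gamma_{\alpha\beta}&=\delta_{\alpha\beta}+D'(\xi_\alpha,\xi_\beta)[y],&
D'(\xi,\eta)&=k_\xi\circ k_\eta-q_{\xi\circ\eta},
\end{align*}
with inverses $\Lambda^{ab}$ and $\Gamma^{\alpha\beta}$. The second fundamental
form of $\tilde M$ is $-\Lambda^{ab}Q_a\otimes Q_bv$. The formulae of Gauss and
O'Neill give, on $H$,
\begin{gather}\label{curv}
\Rc h=\Lambda^{ab}\langle Q_a,h\rangle Q_b-\Lambda^{ab}Q_ahQ_b
+3\Gamma^{\alpha\beta}K_\alpha^ThK_\beta,\\
\label{hess}
\nabla df_0=g_0-\Lambda^{ab}\langle A_a,1\rangle Q_b.
\end{gather}
Now $\tr_HQ_a-\eps^{-1}\langle A_a,1\rangle$ is independent of $n$ as a function
of $y$. Taking $h=g_0$ in~\eqref{curv}, we find that
\begin{equation}\label{E1}
E(g_0,X_0)=\eps E_1,\qquad\text{with $E_1$ independent of $n$}.
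\end{equation}

\subsection{Invariant tensors}\label{s:inv}

The group $U(n)$ acts on $M$. By classical invariant theory and its smooth
version~\cite{Sch,Poe}, every smooth invariant tensor is a polynomial in the
entries of $dx\,dx^*$, $\theta=dx\,x^*$ and $dy$ and their conjugates, with
coefficients which are smooth functions of $y\in\Omega$. The same holds with
smooth dependence on parameters such as $q$.

Such an expression makes sense for every $n$. For any invariant metric, the
manifold for $n$ is totally geodesic in the one for $n+1$, being a component of
the fixed set of a circle. Hence, for large $n$, the curvature and covariant
derivatives have expressions independent of $n$, and taking a trace gives an
expression which is affine in $n$. In particular, \emph{$E(g,X)$, $\cL h$ and
$\cB(h)$ are affine functions of $\eps$}. We may thus treat $\eps$ as a real
parameter near $0$.

A family of invariant tensors is \emph{bounded} if its coefficients are bounded
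in every $C^m$, uniformly in $n$. It is then uniformly bounded as a multilinear
form, and so are its covariant derivatives. For invariant tensors, $O(\eps^k)$
means $\eps^k$ times a bounded family.

On $H$ we have $\langle Q_av,dv\rangle=0=\langle K_\alpha v,dv\rangle$. These
relations express $\theta$ in terms of $dy$ and the component $\theta^\perp$ of
$\theta$ in $i\fg^\perp\subset i\cH$. So an invariant symmetric $2$-tensor may be
written
\begin{equation}\label{split}
h=Q_{\phi(y)}+h',
\end{equation}
where $\phi\colon\Omega\to\cH$ is equivariant and $h'$ is a quadratic form in
$(\theta^\perp,dy)$ with coefficients depending on $y$. Looking over the interior
of $\Omega$ shows that this expression is unique. The rank of $h'$ is bounded
independently of $n$. We let $\cN$ be the Euler operator for the grading in which
$y$ and $\theta$ have degree $1$, while $dy$ and $dx\,dx^*$ have degree $0$.

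When $W=W_0$, complex conjugation also acts on $M$. We call a tensor \emph{fully
invariant} if it is preserved by both $U(n)$ and conjugation. \emph{Every fully
invariant $1$-form is the differential of a function of $|y|^2$.} Indeed, let
$y\in\R e_1$. The stabilizer of $y$ in $G$ projects onto a subgroup of $PU(3)$
containing the diagonal torus, and the weights of $U$ are simple. So the form
involves only the diagonal entries of $\theta^\perp$, and $dy_1$. Conjugation
then excludes everything but $\mathrm{Re}\,dy_1$.

\section{Construction of approximate solitons}\label{s:approx}

\subsection{The limiting operator}

Let $\cL_0$ be the value at $\eps=0$ of the operator $\cL$ of $(g_0,f_0)$, acting
on invariant tensors. For an equivariant linear map $p\colon\cH\to\Herm(W)$, put
\[
S_p=\Lambda^{ab}p_a[y]\,Q_b.
\]
Let $Z$ denote an element of $\Herm(W)$ which is scalar on each irreducible
summand.

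\begin{lemma}\label{l:L0}
In the notation~\eqref{split},
\[
\cL_0(Q_\phi+h')=Q_{\tilde\phi}-\cN h',\qquad\text{where}\quad
\Lambda\tilde\phi=(2-\cN)(\Lambda\phi).
\]
Every invariant symmetric $2$-tensor $R$ can be written as
\begin{equation}\label{solve}
R=\tfrac12\cL_0h-\tfrac12\nabla d(Z[y])+S_p.
\end{equation}
Here $Z$ and $p$ are unique, and $h$ is unique up to tensors of the form
$Z'(dy,dy)+S_{p'}$. There is a canonical choice of $h$, depending smoothly on
parameters.
\end{lemma}
\begin{proof}
By~\eqref{curv}, $\eps\Rc h=Q_{\Lambda^{-1}\phi}+O(\eps)$. To compute
$\Delta_fh$, let $\hat h$ be the expression~\eqref{split} on $V$, and regard
$h=P\hat hP$ as a matrix valued function. Then $\nabla_uh=P(\partial_uh)P$. As
$u$ runs over an orthonormal basis of $H$, the sum
\[
\textstyle\sum_uP(\partial_uP)^2P
=P(\Lambda^{ab}Q_aPQ_b+\Gamma^{\alpha\beta}K_\alpha^TPK_\beta)P
\]
is bounded. So, up to $O(\eps)$, we obtain $\Delta_fh$ by applying the weighted
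horizontal laplacian to the entries of $h$ and restricting to $H$. The first
order part of this laplacian is the vector field
$-\eps\Lambda^{ab}(\tr_HQ_a)Q_bv-X_0=-v+O(\eps)$. Hence it acts as
$\eps\Delta_x-\partial_v+O(\eps)$, where $\Delta_x$ is the flat laplacian in $x$.

The only terms of order $n$ produced by $\Delta_x$ are those in which both
derivatives fall on the same factor $xx^*$. In the limit we therefore obtain the
derivation which sends $xx^*$ to $2/r-2xx^*$, and multiplies $y$ and each
uncontracted factor $x$ by $-1$. Every term of $h-\hat h$ has an uncontracted
factor $Q_av$ or $K_\alpha v$. The derivation only rescales this factor, which
vanishes on $H$. Thus
\begin{equation}\label{limit}
\Delta_f=-\cN+O(\eps)
\end{equation}
on invariant $2$-tensors, and likewise on invariant functions. Since
$\cN\Lambda=2(\Lambda-1)$, we have
$\Lambda(2\Lambda^{-1}-\cN)\phi=(2-\cN)(\Lambda\phi)$. This proves the first
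formula.

On the star-shaped set $\Omega$, an equation $(k-\cN)u=F$ has a smooth solution
exactly when $F$ has no Taylor term of degree $k$: subtract a Taylor polynomial
and integrate along rays. The solution is unique if we require the same of $u$.
So the image of $\cL_0$ is defined by the vanishing of the degree $0$ part of
$h'$ and the degree $2$ part of $\Lambda\phi$. By $G$-invariance these have the
form $Z(dy,dy)$ and $p_a[y]A_a$. The remaining claims follow, because
\begin{equation}\label{hessZ}
\tfrac12\nabla d(Z[y])=Z(dy,dy)-S_{Z\circ q}.\qedhere
\end{equation}
\end{proof}

\subsection{The algebraic equation}

The first obstruction to solving the soliton equation is the term $S_p$
in~\eqref{solve} for $R=E_1$. Write $k^2=\sum_\alpha k_\alpha^2$, which is scalar
on each irreducible summand of $W$. The next lemma is proved in
Appendix~\ref{app}.

\begin{lemma}\label{l:obs}
For $R=E_1$ we have $p=-2\Phi(q)$, where for $C\in\cH$,
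\begin{equation}\label{Phi}
\Phi(q)_C=q_a\circ D(A_a,C)-(k^2-9)\,q_C
+\langle\xi_\alpha\circ\xi_\beta,C\rangle D'(\xi_\alpha,\xi_\beta).
\end{equation}
\end{lemma}

\begin{rem}
The formula holds for any irreducible $G$, with $9$ replaced by $\dim G$. For
$U=\C$, $G=U(1)$ and $W$ of weight $w>0$, it gives $\Phi=(b-1)(b^2-w^2)$. The
root $b=w$ is the K\"ahler quotient, a weighted projective space, and it
corresponds to a soliton of Koiso's type. Our examples are modelled on this root
with $w=2$. The larger group removes the orbifold point.
\end{rem}

For $W=W_0\oplus U$, the map $\Phi$ is the direct sum of the maps defined
by~\eqref{Phi} on $W_0$ and on $U$.

\begin{lemma}\label{l:zero}
\textup{(i)} If $j$ is large, then on $W_0$ the map $\Phi$ has a zero $q_*$ with
$b>1$ and $c>0$, at which $d\Phi$ has two distinct positive eigenvalues.

\textup{(ii)} On $U$ we have $\Phi(\id)=0$, and $d\Phi$ is diagonalizable there
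with positive eigenvalues.
\end{lemma}
\begin{proof}
(i) We have $k^2=4+8\kappa^2$, and by~\eqref{kappa},
\begin{align*}
D(1,1)&=b^2-b,&D'(1,1)&=4-b,\\
D(1,\xi_i)&=(b-1)c\,t_i,&D'(1,\xi_i)&=-(2\kappa+c)t_i,\\
D(\xi_i,\xi_k)&=(c^2-b)\delta_{ik}+(c^2-\tau c)d_{ikl}t_l,&
D'(\xi_i,\xi_k)&=(\kappa^2-b)\delta_{ik}+(\kappa^2-\tau c)d_{ikl}t_l.
\end{align*}
Substitution in~\eqref{Phi} gives $\Phi_1=F_1$ and $\Phi_{\xi_i}=F_2\,t_i$, where
\begin{align*}
F_1&=(b-1)(b^2+8c^2-4-8\kappa^2),\\
F_2&=c\bigl(b^2-2b+3-\tfrac52\tau^2-8\kappa^2-\tfrac52\tau c+\tfrac72c^2\bigr)
-4\kappa+\tfrac52\tau\kappa^2.
\end{align*}
As $j\to\infty$, $(\kappa,\tau)\to(0,\frac45)$. For the limiting values,
$(b,c)=(2,0)$ is a common zero, with jacobian $\mathrm{diag}(4,\frac75)$. The
implicit function theorem gives a nearby zero for large $j$. There $F_2=0$ reads
$(\frac75+o(1))c=(4+o(1))\kappa$, so $c>0$.

(ii) Here $D=D'=0$ and $k^2=9$, so $\Phi(\id)=0$. An equivariant map
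$p\colon\cH\to\cH$ is scalar on each summand, and hence is symmetric. We have
\[
d\Phi(p)_C=A_a\circ\bigl(p_a\circ C+A_a\circ p_C-p_{A_a\circ C}\bigr)
-\langle\xi_\alpha\circ\xi_\beta,C\rangle\,p_{\xi_\alpha\circ\xi_\beta}.
\]
Let $m_C$ denote the symmetric operator $C\circ(\cdot)$ on $\cH$. The inner
products of the first and third terms with $C'$ are $\tr(m_{C'}m_Cp)$ and
$-\tr(m_Cm_{C'}p)$, and these cancel. Also
$A_a\circ(A_a\circ C)=\frac12r^2(C+\langle C,1\rangle)$. So $d\Phi(p)$ is the
composite of $p$ with the equivariant symmetric operator
\[
C\mapsto\tfrac12r^2(C+\langle C,1\rangle)
-\langle\xi_\alpha\circ\xi_\beta,C\rangle\,\xi_\alpha\circ\xi_\beta.
\]
This is at least $\frac12r^2-9>0$, because
$\sum\langle\xi_\alpha\circ C,\xi_\beta\rangle^2\leq\sum|\xi_\alpha\circ C|^2
\leq9|C|^2$.
\end{proof}

From now on $j$ is fixed as in Lemma~\ref{l:zero}, and $n\to\infty$. We call a
quantity \emph{tame} if it is $O(\eps^{-C})$ for some $C$, and \emph{negligible}
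if it is $O(\eps^C)$ for every $C$.

\subsection{Solution to all orders}

Take $W=W_0$ and $q$ near $q_*$. Suppose that the coefficient of $\eps^i$ in
$E(g,X)$ is $R$, where $i\geq1$, and decompose $R$ as in~\eqref{solve}. Add
\begin{equation}\label{corr}
\eps^i\bigl(h,\ -\cB(h)+\tfrac12\grad Z[y]\bigr)
\end{equation}
to $(g,X)$. By~\eqref{lin} and~\eqref{E1}, this replaces $R$ by $S_p$ and leaves
the lower order terms unchanged. We start from $(g_0,X_0)$, repeat for all $i$,
and sum the series by Borel's lemma. The result is a smooth family of fully
invariant pairs $(g,X)$, depending on $(q,\eps)$, for which
$E+2\eps S_{\Phi(q,\eps)}$ vanishes to infinite order at $\eps=0$. Here
$\Phi(q,\eps)$ is smooth, and $\Phi(q,0)=\Phi(q)$ by Lemma~\ref{l:obs}.

By Lemma~\ref{l:zero}, we can solve $\Phi(q_\eps,\eps)=0$ with
$q_\eps=q_*+O(\eps)$. By \S\ref{s:inv}, $X$ is a gradient. We have proved the
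following.

\begin{prop}\label{p:approx}
For large $n$, the manifold $M$ defined by $q_\eps$ carries a fully invariant
pair $(g,f)$ for which $E$ is negligible in every $C^m$, and
\[
g=g_0+O(\eps),\qquad f=\tfrac12+\tfrac12(1-b)|y|^2+O(\eps).
\]
\end{prop}

By an \emph{approximate soliton} we mean any smooth fully invariant pair whose
difference from this one is negligible in $C^5$.

\section{The top of the spectrum}\label{s:spec}

In this section $(g,f)$ is an approximate soliton. We use the first description
of $M$ unless otherwise stated.

\subsection{Functions}

Put $\rho=1+|y|^2/\eps$. By~\eqref{limit}, $\Delta_f\rho=-2\rho+O(1)$, and
clearly $\eps|\nabla\rho|^2\leq C\rho$. Hence
\begin{equation}\label{barrier}
\Delta_f\rho^k\leq-2k\rho^k+C_k\rho^{k-1}\qquad(k\geq1).
\end{equation}
Integration shows that all moments of $\rho$ are bounded. Multiplying the case
$k=1$ by $|u|^2$ and integrating by parts gives, for any tensor $u$,
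\begin{equation}\label{hardy}
\|\rho^{1/2}u\|^2\leq C\bigl(\|u\|^2+\eps\|\nabla u\|^2\bigr).
\end{equation}

Lift the measure to a $G$-invariant measure on $\tilde M$, and use the
coordinates $(e,y)$ from Lemma~\ref{l:mfd}. By $U(n)$-invariance, the measure is
the product of the invariant measure on $\mathit{St}$ with a measure in $y$. Near
$y=0$, the density of the latter is proportional to
$\det(xx^*)^{n-r}e^{-f_0/\eps}$, times the exponential of a function with bounded
derivative. By~\eqref{xx}, it is therefore proportional to
\begin{equation}\label{gauss}
\exp\bigl(-|y|^2/2\eps+O(|y|^4/\eps+|y|+\eps)\bigr).
\end{equation}
So $y/\sqrt\eps$ converges in law, with all moments, to a standard gaussian.

Let $\cP$ be the space of $G$-equivariant $\cH$-valued polynomials of degree at
most $2$ in $(e,y)$, and let $\pi$ be the $L^2$ projection onto $\cP$. The centre
of $G$ has weights $1$ and $-2$ on $e$ and $y$. Hence $\cP$ is spanned by
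\begin{equation}\label{P}
1,\qquad p_a[y]A_a,\qquad p'(eCe^*),
\end{equation}
where $p\colon\cH\to\Herm(W_0)$ and $p'\colon\cH\to\cH$ are equivariant, and $C$
is a traceless hermitian $n\times n$ matrix.

\begin{lemma}\label{l:scalar}
For equivariant functions $u\colon\tilde M\to\cH$ with $\|u\|$ and
$\eps\|\nabla u\|^2$ bounded,
\[
\eps\|\nabla u\|^2\geq3\|u\|^2-3\|\pi u\|^2-o(1).
\]
Here $\nabla u$ is the horizontal derivative.
\end{lemma}
\begin{proof}
The vertical derivative is $O(|u|)$, so we may use the full derivative on
$\tilde M$. By~\eqref{hardy}, we may cut $u$ off to the region
$|y|\leq\eps^{1/3}$ at a cost of $o(1)$. In this region, by~\eqref{gauss}, the
metric and measure agree up to factors $1+o(1)$ with those of the product of
gaussian space $W_0$ with $(\mathit{St},\frac1r|de|^2)$. The two $L^2$ norms on
$\cP$ also agree up to such a factor. So it suffices to treat this product, and
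we can do so one factor at a time.

On gaussian space, the Hermite polynomials of degree $d$ have eigenvalue $d$. On
$\mathit{St}$, put $x=e/\sqrt r$. The vector fields $Y_a=A_ax$ form an
orthonormal frame of the normal bundle, and the mean curvature vector is
$-(2nr-r^2)x$. Since $\sum A_a^2=r^2$, the laplacian is
\[
\Delta_{\mathit{St}}=\Delta_x-\textstyle\sum_aY_a^2-(2nr-2r^2)\,\partial_x,
\]
where $\partial_x$ is the radial vector field. This operator preserves the
filtration of polynomials by degree. The $Y_a$ act on homogeneous polynomials as
symmetric operators, because the $A_a$ are symmetric. So on polynomials of degree
$d$, modulo those of lower degree, the eigenvalues of
$-\eps\Delta_{\mathit{St}}$ are at least $\eps(2nr-2r^2)d=(1-o(1))d$.

Polynomials are dense. Hence the spectrum of the product, on the orthogonal
complement of the polynomials of degree at most $2$, is at least $3-o(1)$.
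\end{proof}

\subsection{Tensors}

\begin{prop}\label{p:spec}
There is a constant $c_0>0$ with the following property. Let $\cF$ be an
irreducible $U(n)$-module of symmetric $2$-tensors and let $\mu\in\R$, both
depending on $n$. Suppose that
\[
\|\cL h-\mu h\|,\qquad\|\dv_fh\|,\qquad(h,\Ric)
\]
are negligible, uniformly for $h\in\cF$ with $\|h\|=1$. Then $\mu\leq-c_0\eps$
for large $n$.
\end{prop}
\begin{proof}
We may suppose that $\mu\geq-\frac1{10}$. Let $h\in\cF$ have norm $1$, and define
an equivariant function $\phi=\phi_aA_a$ by
$\phi_a=\sqrt\eps\,\langle Q_a,h\rangle$. The tensors $\sqrt\eps\,Q_a$ are
pointwise orthonormal up to $O(\eps)$.

\smallbreak\noindent\emph{Step \textup1. The projection $\pi\phi$ is not small.}
Diagonalizing $h$ shows that a bounded trilinear or $4$-linear form $T$ satisfies
$|T(h,\cdot)|\leq C\eps^{-1/2}|h|$ or $|T(h,h)|\leq C\eps^{-1}|h|^2$
respectively. Apply this to $\nabla Q_a$, and to the difference of the curvatures
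of $g$ and $g_0$. Using~\eqref{curv}, we obtain
\begin{gather*}
|\nabla\phi|\leq(1+O(\eps))|\nabla h|+C|h|,\\
\eps\langle\Rc h,h\rangle=\Lambda^{ab}\phi_a\phi_b+O(\eps)|h|^2
=|\phi|^2+O(\eps\rho)|h|^2.
\end{gather*}
In particular $\eps\Rc$ is a bounded operator, so that $\mu$ and
$I=\eps\|\nabla h\|^2$ are bounded. By~\eqref{hardy},
$\eps(\Rc h,h)=\|\phi\|^2+o(1)$. The eigenvalue equation, the
estimate~\eqref{koiso} and Lemma~\ref{l:scalar} now give, up to errors $o(1)$,
\[
I=2\|\phi\|^2-\mu,\qquad I\geq2-2\|\phi\|^2,\qquad
I\geq3\|\phi\|^2-3\|\pi\phi\|^2.
\]
It follows that
\begin{equation}\label{big}
3\|\pi\phi\|^2\geq\|\phi\|^2+\mu-o(1)\geq\tfrac12+\tfrac54\mu-o(1)>\tfrac13.
\end{equation}

\smallbreak\noindent\emph{Step \textup2. The tensor $h$ is correlated with some
$S_p$.} The map $h\mapsto\pi\phi$ is $U(n)$-equivariant and nonzero.
By~\eqref{P}, $\cF$ is the trivial or the adjoint representation. In either case
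we may choose $h$ to be $U(n-1)$-invariant. We now pass to the second description
of $M$. The new variable $y$ includes $x_n$, and $y/\sqrt\eps$ is still
asymptotically gaussian with bounded moments.

We have $\eps\Ric=Q_{\Lambda^{-1}1}+O(\eps)$ by~\eqref{curv}. As $(h,\Ric)$ is
negligible, $(h,Q_1)=o(\eps^{-1/2})$. More generally,
\begin{equation}\label{small}
(h,R)=o(\eps^{-1/2})\quad\text{for every bounded $U(n-1)$-invariant $R$}.
\end{equation}
Indeed, write $R=Q_{\psi(y)}+R'$ as in~\eqref{split}. Then $R'$ has bounded rank,
and $\psi(y)=\psi(0)+O(|y|)$, where $\psi(0)$ is $G$-invariant and hence scalar.

The function $\pi\phi$ lies in the $U(n-1)$-invariant part of $\cP$. This is
spanned by $1$ and the functions $\eps^{-1}p_a[y]A_a$, where now
$p\colon\cH\to\Herm(W_0\oplus U)$, up to errors which are $o(1)$ in $L^2$. (These
errors come from replacing the last column of $e$ by $\sqrt r\,x_n$.) Let $p$ run
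over a fixed basis of eigenvectors of $d\Phi$ at $q_*\oplus\id$, which exists by
Lemma~\ref{l:zero}. The Gram matrix of the spanning functions then has a
nondegenerate limit. Also $(\phi,1)=\sqrt\eps\,(h,Q_1)=o(1)$. So~\eqref{big}
implies that for one of these eigenvectors $p$, with eigenvalue $\sigma>0$,
\begin{equation}\label{corrl}
|(h,S_p)|\geq c_1\sqrt\eps,
\end{equation}
where $c_1>0$ is independent of $n$.

\smallbreak\noindent\emph{Step \textup3. Computation of $\mu$.} We deform the
quadrics along $q^t=(q_\eps\oplus\id)+tp$. The first correction~\eqref{corr} in
the pair of Proposition~\ref{p:approx} comes from a solution of~\eqref{solve}
with $R=E_1$, and this is also a solution in the second description. By
Lemma~\ref{l:L0} it extends to a smooth family of solutions for $q^t$, since the
kernel of $\cL_0$ varies smoothly. Extend the terms of order $\eps^2$ in any
smooth bounded way. This gives $U(n-1)$-invariant pairs $(g^t,X^t)$, passing
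through the pair of Proposition~\ref{p:approx} at $t=0$, with
\[
g^t=g_0^t+O(\eps),\qquad E(g^t,X^t)=-2\eps S_{\Phi(q^t)}+O(\eps^2).
\]
The error terms are smooth in $t$.

Identify the manifolds by moving $\tilde M$ in the normal direction, with
velocity $-\frac12\Lambda^{ab}p_a[y]Q_bv$ at $t=0$. The derivative of $g_0^t$ is
then $-S_p$. Since $\Phi(q^0)=O(\eps)$, the derivatives at $t=0$ are
\[
\dot g=-S_p+O(\eps),\qquad\dot E=-2\eps\sigma S_p+O(\eps^2).
\]
Take the inner product of~\eqref{lin} with $h$. The Lie derivative contributes a
negligible amount, because $\dv_fh$ is negligible and the vector field is tame.
As $\cL$ is symmetric, $-\frac12\mu(\dot g,h)$ and $(\dot E,h)$ agree up to a
negligible error. By~\eqref{small},
\[
\tfrac12\mu\bigl((h,S_p)+o(\eps^{1/2})\bigr)
=-2\eps\sigma(h,S_p)+o(\eps^{3/2}).
\]
With~\eqref{corrl}, this yields $\mu=-(4\sigma+o(1))\eps$.
\end{proof}

\section{Existence of stable solitons}\label{s:exact}

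\subsection{Inverting the linearization}

Let $(g,f)$ be the pair of Proposition~\ref{p:approx}, and let $\mathcal S$ be
the space of fully invariant symmetric $2$-tensors orthogonal to $\nabla df$.
Since $b\neq1$, equations~\eqref{hessZ} and~\eqref{gauss} show that
$\|\nabla df\|$ is bounded below.

\begin{lemma}\label{l:inv}
For large $n$, the operator $(h,a)\mapsto\cL h-2a\nabla df$ is an isomorphism
from the $C^{6,1/2}$ completion of $\mathcal S\times\R$ onto the fully invariant
tensors of class $C^{4,1/2}$. Its inverse has tame norm.
\end{lemma}
\begin{proof}
We first show that the compression of $\cL$ to $\mathcal S$ has no eigenvalue
$\mu$ with $|\mu|\leq\eps^2$. Suppose, along a sequence of values of $n$, that
$\cL h=\mu h+a\nabla df$ with $h\in\mathcal S$ and $\|h\|=1$. Pairing with
$\nabla df$ and $\Ric$, and using~\eqref{ident}, shows that $a$ and $(h,\Ric)$
are negligible. Also $\|\nabla h\|$ is tame.

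By \S\ref{s:inv}, $\dv_fh=du$ for an invariant function $u$ of mean zero.
By~\eqref{ident}, $d(\Delta_f+2-\mu)u$ is negligible in $L^2$. So is
$(\Delta_f+2-\mu)u$, by the Bakry--\'Emery Poincar\'e inequality, since
$\eps\Ric+\nabla df\geq\frac12g$. Moreover $(du,df)=-\eps(h,\nabla df)=0$, so
$(u,f)$ is negligible by~\eqref{ident}.

If $u$ were not negligible, then along a subsequence $\hat u=u/\|u\|$ would
satisfy $\eps\|\nabla\hat u\|^2\to2$. It would also be asymptotically orthogonal
to $1$ and $|y|^2/\eps$, because $b\neq1$, and so $\pi\hat u\to0$. This
contradicts Lemma~\ref{l:scalar}. Thus $u$, and with it $\dv_fh$, is negligible.
Now Proposition~\ref{p:spec} gives $\mu\leq-c_0\eps$, a contradiction.

By elliptic theory the operator is an isomorphism, and $\|h\|+|a|$ is bounded by
a tame multiple of $\|\cL h-2a\nabla df\|$. It remains to bound $h$ in
$C^{6,1/2}$ by $\|h\|$ and the $C^{4,1/2}$ norm of $\cL h$, with tame constants.
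This follows from three estimates.

First, the Schauder estimate
\[
\|h\|_{C^{6,1/2}}\leq\eps^{-C}\bigl(\|\cL h\|_{C^{4,1/2}}+\sup|h|\bigr)
\]
holds. Indeed, the constant in the euclidean Schauder estimate grows at most
polynomially with the dimension, as one sees from the heat kernel. The
derivatives of $f$ and of the curvature are tame. So, pulled back by the
exponential map to a ball whose radius is a large power of $\eps$, the operator
$\eps^{-1}\cL$ is a small perturbation of the flat laplacian.

Second, $\Delta_f|h|\geq-C_0|h|-|\cL h|$ where $h\neq0$, because $\eps\Rc$ is
bounded. Take $k=C_0+1$. By~\eqref{barrier}, there is a constant $C_1$ such that
$\Delta_f\rho^k\leq-k\rho^k$ where $\rho\geq C_1$. At a maximum of $|h|/\rho^k$
we therefore have either $\rho\leq C_1$ or $|h|\leq|\cL h|$. Hence
\[
\sup|h|\leq C\eps^{-k}\bigl(\sup\nolimits_{\rho\leq C_1}|h|+\sup|\cL h|\bigr).
\]

Third, $|h|$ is a function of $y\in\R^6$ alone. By~\eqref{gauss}, for
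$0<\eta<\sqrt\eps$,
\[
\sup\nolimits_{\rho\leq C_1}|h|\leq C\eta\sup|\nabla h|+C\eta^{-3}\|h\|.
\]
Taking $\eta$ to be a large power of $\eps$, we can absorb the term in
$\nabla h$.
\end{proof}

\subsection{The main theorem}

We can now remove the error term and read off the spectrum.

\begin{thm}\label{t:main}
Let $j\equiv10\bmod12$ be sufficiently large, and put $r=\frac12(j+1)(j+2)$. For
every sufficiently large $n$, the compact simply connected manifold $M$ of
\S\ref{s:mfds}, of dimension $2nr-r^2-3$, carries a shrinking Ricci soliton which
is not Einstein and is strictly linearly stable. More precisely,
$\cL\leq-c_0\eps$ on $\mathcal V$, with $c_0>0$ independent of $n$.
\end{thm}
\begin{proof}
With $(g,f)$ as in Proposition~\ref{p:approx}, consider the equation
\[
E\bigl(g+h,\ (1+a)\grad f-\cB(h)\bigr)=0,\qquad(h,a)\in\mathcal S\times\R.
\]
Its value at $(0,0)$ is negligible. By~\eqref{lin}, its linearization is
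$-\frac12\cL h+a\nabla df$ up to a negligible term, and so has a tame inverse by
Lemma~\ref{l:inv}. The remainder involves at most two derivatives of $h$. It
satisfies the usual quadratic estimate from $C^{6,1/2}$ to $C^{4,1/2}$, with a
tame constant, on a ball whose radius is a fixed power of $\eps$. The contraction
principle gives a solution which is negligible in $C^{6,1/2}$. It is smooth,
because the equation is elliptic for small $h$.

The vector field is fully invariant, so it is the gradient of a function $f'$
with respect to $g'=g+h$. Thus $(g',f')$ is a soliton. After adding a constant to
$f'$, it is also an approximate soliton in the sense of
section~\ref{s:approx}. Since $b\neq1$, the function $f'$ is not constant, and so
$g'$ is not Einstein.

The space $\mathcal V$ of this soliton is spanned by eigentensors of $\cL$, and
each eigenspace is a finite dimensional $U(n)$-module.
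Proposition~\ref{p:spec} applies to an irreducible submodule of the top
eigenspace, and gives the stated bound.
\end{proof}

A strictly stable soliton has no infinitesimal solitonic deformations. It is
therefore isolated among solitons, up to scale and diffeomorphism~\cite{PS}.
Kr\"oncke~\cite{Kro} has shown that a linearly stable compact soliton, all of
whose infinitesimal deformations are integrable, is a local maximum of $\nu$. He
also showed that a normalized Ricci flow starting close to a local maximum
converges, modulo diffeomorphisms, to a nearby soliton. We deduce the following.

\begin{cor}
Each soliton of Theorem~\ref{t:main} is a local maximum of Perelman's entropy.
There is an open set of metrics on $M$, with no symmetry assumption, for which
the normalized Ricci flow converges to this non-Einstein soliton, up to scale and
diffeomorphism.
\end{cor}

\begin{rem}
The dimension of $M$ is odd, so these solitons are not K\"ahler. They are also
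irreducible: on a product, a combination of the Ricci tensors of the factors lies
in $\mathcal V$ and has eigenvalue $2$.
\end{rem}

\begin{rem}
The argument gives no explicit bound on $n$. We do not know the least dimension
in which a stable non-Einstein compact soliton exists, or whether there is a
K\"ahler example.
\end{rem}

\appendix

\section{Proof of Lemma \ref{l:obs}}\label{app}

By~\eqref{curv} and~\eqref{hess},
\[
E_1=\Lambda^{ab}\chi(A_a)\,Q_b-\Lambda^{ab}Q_aPQ_b
+3\Gamma^{\alpha\beta}K_\alpha^TPK_\beta,
\]
where $\chi(C)=\tr_HQ_C-\eps^{-1}\langle C,1\rangle$. Up to a constant,
\[
\chi(C)=-\Lambda^{ab}\langle Q_CQ_av,Q_bv\rangle
-\Gamma^{\alpha\beta}\langle Q_CK_\alpha v,K_\beta v\rangle.
\]
Write $E_1=Q_\phi+h'$. Restricting to the directions with $\theta=0=dy$ gives
\[
\phi=\Lambda^{-1}\chi-\Sigma,\qquad
\Sigma=\Lambda^{ab}A_a\circ A_b-3\Gamma^{\alpha\beta}\xi_\alpha\circ\xi_\beta.
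\]
By irreducibility, $\sum A_a^2=r^2$ and $\sum\xi_\alpha^2=9$. So at $y=0$,
$\Sigma$ is the scalar $s=r^2-27$.

Restricting instead to the directions in $W$ at $y=0$, we find that the degree
$0$ part of $h'$ is $-Z(dy,dy)$, with
\[
Z=\textstyle\sum_aq_a^2-3k^2-s\,q_1.
\]
By~\eqref{hessZ}, this is the $Z$ in~\eqref{solve}, and
\[
p_C=\chi(C)_2-\langle\Lambda\Sigma,C\rangle_2-Z\circ q_C.
\]
Here the subscript $2$ denotes the element of $\Herm(W)$ representing the part of
degree $2$ in $y$. Put
\[
D_1=D(A_a,A_a\circ C),\qquad
D_2=\langle\xi_\alpha\circ\xi_\beta,C\rangle D'(\xi_\alpha,\xi_\beta).
\]
Using~\eqref{xx}, and expanding $\Lambda^{-1}$ and $\Gamma^{-1}$ to first order,
we obtain
\begin{align*}
\chi(C)_2&=-q_aq_Cq_a+q_{A_aCA_a}+D_1
-k_\alpha q_Ck_\alpha+q_{\xi_\alpha C\xi_\alpha}+D_2,\\
\langle\Lambda\Sigma,C\rangle_2&=s\,(q_1\circ q_C-q_C)-D_1+3D_2.
\end{align*}

Equivariance of $q$ gives
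$[k_\alpha,[k_\alpha,q_C]]=q_{[\xi_\alpha,[\xi_\alpha,C]]}$, and hence
\[
k_\alpha q_Ck_\alpha-q_{\xi_\alpha C\xi_\alpha}=(k^2-9)q_C.
\]
Also $BCB+B^2\circ C=2B\circ(B\circ C)$ for any $B$ and $C$. This yields
\begin{gather*}
q_aq_Cq_a+\bigl(\textstyle\sum_aq_a^2\bigr)\circ q_C=2q_a\circ(q_a\circ q_C),\\
q_{A_aCA_a}+2D_1=2q_a\circ q_{A_a\circ C}-r^2q_C.
\end{gather*}
Adding up, the terms in $q_1\circ q_C$ cancel, and
\[
p_C=-2q_a\circ D(A_a,C)+(2k^2+9+s-r^2)\,q_C-2D_2.
\]
Since $9+s-r^2=-18$, this is $-2\Phi(q)_C$. \qed

\end{document}
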